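\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Partial fractions and the monodromy conjecture]{Partial fractions and the Strong Monodromy Conjecture for hyperplane arrangements}
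\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof of the $n/d$ Conjecture of Budur--Musta\c{t}\u{a}--Teitler, and hence a simpler proof of the Strong Monodromy Conjecture for hyperplane arrangements, a theorem of Davis--Yang and Wu. Our tool is a pairing between polynomials and rational functions, built from partial fractions. The argument covers arbitrary multiplicities and Budur's multivariate conjectures, and uses no $D$-module theory, Hodge theory or vanishing theorems.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we find roots of the Bernstein--Sato polynomial $b_f(s)$ of a hyperplane arrangement by a direct calculation. We evaluate the functional equation at negative integers and pair both sides with a well-chosen polynomial. One side becomes $b_f(s)$ divided by a product of linear factors, and the other becomes a polynomial in $s$. The linear factors must therefore divide $b_f(s)$.

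\subsection{The Strong Monodromy Conjecture for hyperplane arrangements}

Let $F=(f_1,\dots,f_k)$ be a tuple of nonzero polynomials on $\C^n$ with nonconstant product $f$. The \emph{Bernstein--Sato ideal} $B_F$ consists of those $b\in\C[s_1,\dots,s_k]$ for which
\begin{equation}\label{eq:functional}
b(\bs s)\,f_1^{s_1}\cdots f_k^{s_k}=P(\bs s)\,f_1^{s_1+1}\cdots f_k^{s_k+1}
\end{equation}
for some holomorphic differential operator $P(\bs s)$ depending polynomially on $\bs s$. When $k=1$, its monic generator is $b_f(s)$. The Strong Monodromy Conjecture of Igusa \cite{Igusa} and Denef--Loeser \cite{DL} compares the roots of $b_f(s)$ with the poles of the $p$-adic zeta functions $Z_{f,p}(s)=\int_{\Z_p^n}|f|_p^s\,dx$ and of the topological zeta function, recalled in \eqref{eq:zeta}. Our aim is to reprove the following theorem.

\begin{thm}\label{thm:SMC}
Let $f\in\C[x_1,\dots,x_n]$ be a product of polynomials of degree one, not necessarily distinct.
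\begin{enumerate}
\item Every pole of the global or local topological zeta function of $f$ is a root of $b_f(s)$.
\item If $f$ has rational coefficients and $p$ is any prime, then the real part of every pole of $Z_{f,p}(s)$ is a root of $b_f(s)$.
\end{enumerate}
\end{thm}

The arrangement defined by such an $f$ is \emph{central} if its factors are linear forms, and \emph{essential} if moreover they span $(\C^n)^*$. It is \emph{indecomposable} if in no system of linear coordinates is $f$ a product of two nonconstant polynomials without a common variable. Budur, Musta\c{t}\u{a} and Teitler \cite{BMT} reduced Theorem \ref{thm:SMC} to their $n/d$ Conjecture, which is the case $k=1$, $c=n$ of the next statement.

\begin{thm}\label{thm:nd}
Suppose that $f=f_1\cdots f_k$ defines a central essential indecomposable arrangement in $\C^n$. Put $d_j=\deg f_j$ and $d=\deg f$, and let $c$ be an integer with $n\le c\le d$. Then
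\[ d_1s_1+\dots+d_ks_k+c \]
divides every element of $B_F$. In particular, $b_f(-c/d)=0$.
\end{thm}

The case $c=n$ with $k$ arbitrary was conjectured by Budur \cite{Budur}, who showed that it has the following consequence.

\begin{thm}\label{thm:multi}
If $f_1\cdots f_k$ defines a hyperplane arrangement, then the polar locus of the topological zeta function of $F$ lies in the zero locus of $B_F$.
\end{thm}

These statements are known, and what is new here is the proof of Theorem \ref{thm:nd}. After partial results including \cite{BSY,Walther,XY}, Davis and Yang \cite{DY} proved the conjectures using multivariate $V$-filtrations and mixed Hodge modules. They also obtained the roots $-c/d$ for $n<c<d$. Wu \cite{Wu} gave another proof for $k=1$, which Tan and Xiang \cite{TX} extended to Theorem \ref{thm:nd} as stated. That method, as presented in \cite{TX}, pushes forward nearby cycles of relative $D$-modules from a log resolution, and rests on a vanishing theorem for logarithmic polyvector fields on an exceptional divisor. For general $f$, Budur, Shi and Zuo \cite{BSZ} obtain roots from the divisors of the log canonical modification, using logarithmic Akizuki--Nakano vanishing and Archimedean zeta integrals.

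The proof of Theorem \ref{thm:nd} below quotes no outside result. It uses partial fractions and the fact that a homogeneous rational function of negative degree without poles is zero. A resolution appears only afterwards, in the standard list of candidate poles of the zeta functions.

\subsection{The residue pairing}

We will attach to a polynomial $p$, and a rational function $q$ with poles on hyperplanes, a rational function $\langle p,q\rangle$ of the dual variables $\xi$. In one variable it is the product of a Laplace transform and a residue: for $\mu,\nu\ge0$,
\[ \langle x^\mu,x^{-\nu-1}\rangle=\int_0^\infty x^\mu e^{-\xi x}dx\cdot\operatorname*{Res}_{x=0}\frac{e^{\xi x}}{x^{\nu+1}}=\frac{\mu!}{\nu!}\,\xi^{\nu-\mu-1}. \]
Thus $\langle x^{m+i},x^{-m}\rangle$ is a polynomial in $m$ when $i\ge-1$, but equals $1/(m-1)$ when $i=-2$.

Both features persist when $x^m$ is replaced by a product of powers of linear forms. A factor with logarithmic poles gives a polynomial in the exponents (Theorem \ref{thm:polynomial}), while a suitable product of two such factors gives the reciprocal of a product of $n$ affine-linear functions of the exponents (Theorem \ref{thm:product}). For an indecomposable arrangement, one of these functions is the total degree minus $n$. This is where the root $-n/d$ comes from.

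The ingredients have precedents. Lemmas \ref{lem:partial} and \ref{lem:psi} belong to the theory of the Jeffrey--Kirwan residue and Laplace transforms of cones \cite{JK,BV}; we include their short proofs. The pairing is modelled on the twisted period relations of Cho--Matsumoto \cite{CM}, and Theorem \ref{thm:product} on Matsumoto's formula for intersection numbers of logarithmic forms \cite{Matsumoto}. Since our exponents are integers, no twisted cohomology is needed. The device of multiplying \eqref{eq:functional} by a product of linear forms in order to reach $c>n$ is taken from \cite{DY}.

\subsection{Outline of the paper}
We construct the pairing in \S\ref{sec:pairing}, evaluate it on powers of linear forms in \S\ref{sec:powers}, and prove the three theorems above in \S\ref{sec:SMC}.

\subsection{Notation and conventions}
We write $x_1,\dots,x_n$ for the coordinates on $\C^n$ and $\xi_1,\dots,\xi_n$ for the dual coordinates. Linear forms are homogeneous and nonzero, and lines pass through the origin. Bold letters denote vectors, and $\ell^{\bs m}=\ell_1^{m_1}\cdots\ell_r^{m_r}$. We write $\bs m\gg0$ when all entries of $\bs m$ are sufficiently large integers. The degree of a rational function, in one variable or in all of them, is that of its numerator minus that of its denominator.

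\section{The residue pairing: construction and first properties}\label{sec:pairing}

In this section, we define the pairing and compute its poles in terms of the same pairing in one variable fewer. Everything we need about it is collected in Proposition \ref{prop:pairing}.

\subsection{Partial fractions}\label{subsec:partial}

Let $\cR$ be the graded ring of fractions $g/\lambda_1\cdots\lambda_N$, where $g$ is a polynomial on $\C^n$ and the $\lambda_i$ are linear forms, possibly repeated. Let $\cR^\vee$ be the corresponding ring in the variables $\xi$. Call a fraction \emph{degenerate} if the $\lambda_i$ do not span $(\C^n)^*$. The degenerate fractions span a graded subspace $\cN\subset\cR$, stable under differentiation and under multiplication by polynomials. A \emph{simple fraction} is one of the form $1/\lambda_1\cdots\lambda_n$, where the $\lambda_i$ form a basis. For $n=0$ we have $\cR=\C$ and $\cN=0$, and $1$ is a simple fraction.

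\begin{lem}\label{lem:partial}
A homogeneous fraction of degree greater than $-n$ lies in $\cN$. One of degree $-n$ is, modulo $\cN$, a linear combination of simple fractions in the forms of its denominator.
\end{lem}

\begin{proof}
Suppose that distinct forms in the denominator satisfy $\lambda_0=c_1\lambda_1+\dots+c_e\lambda_e$. Multiply by $1=\sum_i c_i\lambda_i/\lambda_0$, cancel, and repeat on every term whose denominator still contains all of $\lambda_1,\dots,\lambda_e$. This process stops, and each resulting term has fewer distinct forms in its denominator. So we may assume that the distinct forms are independent. If they are not a basis, the fraction is degenerate. If they are a basis, expand the numerator in that basis. We obtain Laurent monomials, each of which is degenerate unless all $n$ exponents are negative.
\end{proof}

Let $n\ge1$ and let $L\subset\C^n$ be a line. By a linear change of determinant $\pm1$, choose coordinates $(y,t)=(y_1,\dots,y_{n-1},t)$ with $L=\{y=0\}$, and let $(\eta,\tau)$ be the dual coordinates. We mark objects formed in the variables $y$ and $\eta$ with a prime. A fraction $q$ has an expansion at $t=\infty$,
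\begin{equation}\label{eq:expansion}
q=\sum_\nu q_\nu(y)\,t^{-\nu-1},
\end{equation}
and the product of those forms in its denominator that vanish on $L$ is a denominator for every $q_\nu$. Put $\res_tq=q_0$. Then
\begin{equation}\label{eq:resN}
\res_t\cN\subset\cN'.
\end{equation}
Indeed, if no form in the denominator of a degenerate fraction involves $t$, its residue is zero. If one does, then those that do not involve $t$ span a space of dimension at most $n-2$.

For $\phi_1,\phi_2\in\cR^\vee$, write $\phi_1\equiv_L\phi_2$ if $\phi_1-\phi_2$ has no pole along the hyperplane $L^\perp=\{\tau=0\}$. We call the class of $\phi_1$ under this relation its \emph{polar part at $L$}. An element of $\cR^\vee$ whose polar parts all vanish is a polynomial. Hence
\begin{equation}\label{eq:liouville}
\begin{gathered}
\text{a homogeneous element of $\cR^\vee$ of negative degree}\\
\text{is determined by its polar parts.}
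\end{gathered}
\end{equation}

\subsection{The pairing}

For a simple fraction $\sigma=1/\lambda_1\cdots\lambda_n$, let $v_1,\dots,v_n\in\C^n$ be the basis dual to the $\lambda_i$, and put
\[ \widehat\sigma=\frac1{\det(\lambda_1,\dots,\lambda_n)^2\,\xi(v_1)\cdots\xi(v_n)}\in\cR^\vee. \]

\begin{lem}\label{lem:psi}
There is a unique linear map $\psi\colon\cR\to\cR^\vee$ that kills $\cN$, kills the homogeneous elements of degree other than $-n$, and sends each simple fraction $\sigma$ to $\widehat\sigma$. For every line $L$ and every $q\in\cR$,
\begin{equation}\label{eq:psi}
\psi(q)\equiv_L\tau^{-1}\psi'(\res_tq).
\end{equation}
\end{lem}

\begin{proof}
We use induction on $n$, with $\psi=\mathrm{id}$ for $n=0$. We first check that
\begin{equation}\label{eq:simple}
\widehat\sigma\equiv_L\tau^{-1}\psi'(\res_t\sigma).
\end{equation}
If at least two of the $\lambda_i$ involve $t$, then $\res_t\sigma=0$, and no $v_i$ lies on $L$, so $\widehat\sigma$ has no pole along $\tau=0$. Otherwise exactly one does, say $\lambda_n=ct+\kappa(y)$, and $\res_t\sigma=1/(c\lambda_1\cdots\lambda_{n-1})$. In this case $\xi(v_n)=\tau/c$, the determinant is $\pm c\det'(\lambda_1,\dots,\lambda_{n-1})$, and the $y$-components of $v_1,\dots,v_{n-1}$ form the basis dual to $\lambda_1,\dots,\lambda_{n-1}$. This gives \eqref{eq:simple}.

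Now suppose that a combination $\sum c_\sigma\sigma$ of simple fractions lies in $\cN$. By \eqref{eq:simple} and \eqref{eq:resN}, all polar parts of $\sum c_\sigma\widehat\sigma$ vanish, so this sum is zero by \eqref{eq:liouville}. Together with Lemma \ref{lem:partial}, this proves that $\psi$ exists and is unique. Finally, \eqref{eq:psi} holds for simple fractions by \eqref{eq:simple}, and both sides vanish on $\cN$ and in degrees other than $-n$.
\end{proof}

\begin{defn}
The \emph{residue pairing} of a polynomial $p$ and a fraction $q\in\cR$ is
\[ \langle p,q\rangle=\sum_{\bs\gamma\in\Z_{\ge0}^n}\frac{\xi^{\bs\gamma}}{\bs\gamma!}\cdot p(-\partial_\xi)\,\psi(x^{\bs\gamma}q)\in\cR^\vee. \]
\end{defn}

The sum is finite, since for homogeneous $q$ only the terms with $|\bs\gamma|=-n-\deg q$ contribute. As $\sum\xi^{\bs\gamma}x^{\bs\gamma}/\bs\gamma!=e^{\xi(x)}$, it is unaffected by linear changes of coordinates of determinant $\pm1$.

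\begin{prop}\label{prop:pairing}
The residue pairing has the following properties.
\begin{enumerate}
\item\label{itm:degree} It vanishes for $q\in\cN$. If $p$ and $q$ are homogeneous, then $\langle p,q\rangle$ is homogeneous of degree $-2n-\deg p-\deg q$.
\item\label{itm:parts} We have $\langle p,\partial_{x_j}q\rangle=-\xi_j\langle p,q\rangle$.
\item\label{itm:polar} Let $L$ be a line, write $p=\sum_\mu p_\mu(y)t^\mu$, and expand $q$ as in \eqref{eq:expansion}. Then
\begin{equation}\label{eq:polar}
\langle p,q\rangle\equiv_L\sum_{0\le\nu\le\mu}\frac{\mu!}{\nu!}\,\tau^{\nu-\mu-1}\,\langle p_\mu,q_\nu\rangle'.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Part \eqref{itm:degree} is immediate from the definition. For \eqref{itm:parts}, elements of degree $1-n$ lie in $\cN$ by Lemma \ref{lem:partial}, so $\psi\circ\partial_{x_j}=0$. Hence $\psi(x^{\bs\gamma}\partial_{x_j}q)=-\gamma_j\psi(x^{\bs\gamma}q/x_j)$, and we sum over $\bs\gamma$.

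For \eqref{itm:polar}, work in the coordinates $(y,t)$ and write $\bs\gamma=(\bs\beta,\nu)$. By \eqref{eq:psi} we have $\psi(y^{\bs\beta}t^\nu q)\equiv_L\tau^{-1}\psi'(y^{\bs\beta}q_\nu)$. The relation $\equiv_L$ is preserved by the operator
\[ \frac{\eta^{\bs\beta}\tau^\nu}{\bs\beta!\,\nu!}\,p_\mu(-\partial_\eta)(-\partial_\tau)^\mu. \]
Apply it and sum over $\bs\beta$, $\mu$ and $\nu$. This gives \eqref{eq:polar} with the sum extended over all $\mu,\nu\ge0$, and the terms with $\nu>\mu$ have no pole along $\tau=0$.
\end{proof}

\section{The residue pairing on powers of linear forms}\label{sec:powers}

In this section, we fix linear forms $\ell_1,\dots,\ell_r$ on $\C^n$ and pair multiples of $\ell^{\bs m}$ with multiples of $\ell^{-\bs m}$. Both of our results are proved by induction on $n$, using \eqref{eq:polar}.

\subsection{Polynomiality}

Call a fraction \emph{logarithmic} if it is a sum of terms $g/\ell_{i_1}\cdots\ell_{i_e}$, where $g$ is a polynomial and $\ell_{i_1},\dots,\ell_{i_e}$ are linearly independent ($e=0$ is allowed).

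\begin{thm}\label{thm:polynomial}
Let $u$ be logarithmic and let $w$ be a polynomial. Then, for $\bs m\gg0$,
\[ \Phi(\bs m)=\langle u\,\ell^{\bs m},\,w\,\ell^{-\bs m}\rangle \]
is given by a polynomial in $\bs m$ with coefficients in $\cR^\vee$.
\end{thm}

\begin{proof}
The case $n=0$ is trivial, so let $n\ge1$. We may assume that the $\ell_i$ span $(\C^n)^*$, since otherwise $\Phi=0$, and that $u$ and $w$ are homogeneous. As $\deg u\ge-n$, the degree $-2n-\deg u-\deg w$ of $\Phi(\bs m)$ is negative, and it does not depend on $\bs m$.

By \eqref{eq:polar}, the polar part of $\Phi(\bs m)$ at $L$ is zero unless the $\ell_i$ vanishing on $L$ span a space of dimension $n-1$, because otherwise every $q_\nu$ is degenerate. This leaves a finite set of lines, independent of $\bs m$. By \eqref{eq:liouville}, $\Phi(\bs m)$ is recovered from its polar parts at these lines by a fixed linear map. It is therefore enough to show that each polar part is a polynomial in $\bs m\gg0$.

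Fix $L$, and write
\[ \ell^{\bs m}=C\,G(y)\,t^M E,\qquad E=\prod_{\ell_i|_L\ne0}\Bigl(1+\frac{\kappa_i(y)}t\Bigr)^{m_i}. \]
Here $G$ is the product of the $\ell_i^{m_i}$ with $\ell_i|_L=0$, the integer $M$ is the sum of the other $m_i$, the other $\ell_i$ are proportional to $t+\kappa_i(y)$, and $C$ is a nonzero scalar, which cancels in the pairing. Since the $\ell_i$ span, $M$ is large for $\bs m\gg0$. Expand at $t=\infty$:
\[ uE=\sum_{i\le i_0}u_i\,t^i,\qquad wE^{-1}=\sum_{j\le j_0}w_j\,t^j, \]
where $i_0$ and $j_0$ do not depend on $\bs m$. By the binomial series, each $u_i$ and $w_j$ is a polynomial in $\bs m$. The coefficients of $u_i$ are logarithmic for the forms vanishing on $L$, and those of $w_j$ are polynomials in $y$. For $M>j_0$, formula \eqref{eq:polar} with $\mu=M+i$ and $\nu=M-j-1$ reads
\[ \Phi(\bs m)\equiv_L\sum_{\substack{i\le i_0,\ j\le j_0\\ i+j\ge-1}}\frac{(M+i)!}{(M-j-1)!}\,\tau^{-i-j-2}\,\langle u_iG,\,w_jG^{-1}\rangle'. \]
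The index set is finite and independent of $\bs m$. The ratio of factorials is a polynomial in $M$ of degree $i+j+1$, and the last factor is a polynomial in $\bs m\gg0$ by bilinearity and induction.
\end{proof}

\subsection{A product formula}

We now assume that $\ell_j=x_j$ for $1\le j\le n$, and that all $m_i\ge2$. The \emph{support} of a linear form is the set of $j$ such that $x_j$ occurs in it. For $S\subset[n]=\{1,\dots,n\}$, let $I(S)$ be the set of $i$ such that $\ell_i$ has support in $S$, and put
\[ a(S)=\sum_{i\in I(S)}m_i-|S|. \]
This number is positive when $S$ is nonempty.

\begin{thm}\label{thm:product}
Suppose that $\ell_1\cdots\ell_r$ is indecomposable. There are a linear combination $\omega$ of simple fractions in the $\ell_i$, and nonempty sets $T_1,\dots,T_n\subset[n]$ with $T_n=[n]$, all independent of $\bs m$, such that
\[ \Bigl\langle\frac{\omega\,\ell^{\bs m}}{x_1\cdots x_n},\,\ell^{-\bs m}\Bigr\rangle=\frac1{a(T_1)\cdots a(T_n)}. \]
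\end{thm}

To prove this, we first derive a recursion valid for every $\omega$. Let $A_S$ be the span of the simple fractions in the variables $(x_j)_{j\in S}$ made from the forms $\ell_i$ with $i\in I(S)$. For $j\in S$, the computation in the proof of Lemma \ref{lem:psi} shows that $\res_{x_j}A_S\subset A_{S\setminus j}$. Using the pairing in these variables, define
\[ J_S(\omega)=\Bigl\langle\frac{\omega\,G_S}{\prod_{j\in S}x_j},\,\frac1{G_S}\Bigr\rangle\quad\text{for }\omega\in A_S,\qquad\text{where } G_S=\prod_{i\in I(S)}\ell_i^{m_i}. \]
The first entry is a polynomial because all $m_i\ge2$. Note that $J_\emptyset$ is the identity of $\C$.

\begin{lem}\label{lem:recursion}
The function $J_S(\omega)$ is a constant, and for nonempty $S$,
\begin{equation}\label{eq:recursion}
a(S)\,J_S(\omega)=\sum_{j\in S}J_{S\setminus j}(\res_{x_j}\omega).
\end{equation}
Moreover, $J_S(\omega)=0$ if $\omega$ is a sum of degenerate fractions.
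\end{lem}

\begin{proof}
We use induction on $|S|$, and may assume that $S=[n]$ with $n\ge1$. Put $G=G_S$ and $p=\omega G/(x_1\cdots x_n)$. We claim that, for each $j$,
\begin{equation}\label{eq:onepole}
\langle p,\,x_j/G\rangle=\xi_j^{-1}J_{S\setminus j}(\res_{x_j}\omega).
\end{equation}
By induction, the right side is a constant multiple of $\xi_j^{-1}$. Both sides have degree $-1$, so by \eqref{eq:liouville} it suffices to compare polar parts.

Fix a line $L$, let $M=\deg_tG$, and apply \eqref{eq:polar} to $q=x_j/G$. Every simple fraction has degree at most $-1$ in $t$. This applies to $1/(x_1\cdots x_n)$ and to the terms of $\omega$, so $p_\mu\ne0$ forces $\mu\le M-2$. On the other hand, $q_\nu\ne0$ forces $\nu\ge M-2$. The first inequality is strict unless $L$ is a coordinate axis, and the second is strict if $x_j$ vanishes on $L$. So the polar part is zero unless $L$ is the $x_j$-axis. In that case, take $t=x_j$ and let $y$ be the remaining coordinates. Then $M\ge2$, and the only term of \eqref{eq:polar} is the one with $\mu=\nu=M-2$. The leading coefficient of $G$ in $t$ is a scalar multiple of $G_{S\setminus j}$, so this term is the right side of \eqref{eq:onepole}. The claim follows.

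Euler's identity gives $\sum_j\partial_{x_j}(x_j/G)=-a(S)/G$. Pairing with $p$, and using Proposition \ref{prop:pairing}\eqref{itm:parts} and \eqref{eq:onepole}, we obtain \eqref{eq:recursion}. The other two assertions follow from \eqref{eq:recursion}, \eqref{eq:resN} and induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
We first construct the sets $T_j$. Make each $S\subset[n]$ into a graph by joining two elements when both lie in the support of some $\ell_i$ with $i\in I(S)$. Each such support lies in one connected component of $S$, so the components are connected for their own graph structure. Indecomposability implies that $[n]$ is connected.

Put $T_n=[n]$. Suppose that a connected set $T_j\ni j$ has been constructed, and let $K$ be a component of $T_j\setminus j$. As $T_j$ is connected, some $\ell_i$ with $i\in I(T_j)$ has support meeting both $K$ and its complement. This support must contain $j$, since otherwise it would lie in one component of $T_j\setminus j$. Choose an element $h\in K$ of the support. Set $T_h=K$, call $\pi(h)=j$ the \emph{parent} of $h$, and let $\lambda_h$ be the multiple of $\ell_i$ in which $x_j$ has coefficient $1$. Doing this for every $K$, and continuing, we obtain a tree on $[n]$ with root $n$, in which $T_j$ consists of $j$ and its descendants.

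Call $S$ \emph{closed} if $T_j\subset S$ for all $j\in S$, and call $j\in S$ a \emph{top} of $S$ if it has no parent in $S$. Removing a top from a closed set leaves a closed set. A closed set $S$ is the disjoint union of the $T_j$ over its tops $j$, and likewise $I(S)$ is the disjoint union of the corresponding $I(T_j)$. To see the latter, let $i\in I(S)$ and let $T_h$ be the smallest of our sets containing the support of $\ell_i$. By minimality the support contains $h$, so $h\in S$, and $T_h\subset T_j$ for a top $j$. Therefore
\begin{equation}\label{eq:additive}
a(S)=\sum_{j\text{ a top of }S}a(T_j).
\end{equation}

For closed $S$, consider the fraction
\[ \rho_S=\prod_{j\in S}\frac1{x_j}\prod_{h:\,\pi(h)\in S}\frac{x_{\pi(h)}}{\lambda_h}. \]
It has degree $-|S|$ and involves only the variables indexed by $S$. For $j\in S$, we claim that
\begin{equation}\label{eq:resrho}
\res_{x_j}\rho_S=\begin{cases}\rho_{S\setminus j},&\text{if $j$ is a top of $S$,}\\0,&\text{otherwise.}\end{cases}
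\end{equation}
In the first case, $\rho_S=\rho_{S\setminus j}\,x_j^{-1}\prod_{\pi(h)=j}x_j/\lambda_h$, where $\rho_{S\setminus j}$ is free of $x_j$ and each $x_j/\lambda_h$ tends to $1$ as $x_j\to\infty$. In the second case, no factor of $\rho_S$ has positive degree in $x_j$, while $1/x_j$ and $x_{\pi(j)}/\lambda_j$ both have degree $-1$. This proves \eqref{eq:resrho}.

By Lemma \ref{lem:partial}, we may choose $\omega_S\in A_S$ differing from $\rho_S$ by a sum of degenerate fractions. Then $\omega_\emptyset=1$, and by \eqref{eq:resN} the $\omega_S$ satisfy \eqref{eq:resrho} modulo degenerate fractions. So Lemma \ref{lem:recursion} gives
\[ a(S)\,J_S(\omega_S)=\sum_{j\text{ a top of }S}J_{S\setminus j}(\omega_{S\setminus j}). \]
By \eqref{eq:additive} and induction on $|S|$, we conclude that $J_S(\omega_S)=\prod_{j\in S}a(T_j)^{-1}$. Now take $\omega=\omega_{[n]}$.
\end{proof}

\begin{example}
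For the forms $x_1,x_2,x_1+x_2$, we get $T_1=\{1\}$, $T_2=\{1,2\}$ and $\omega=1/(x_1(x_1+x_2))$. The pairing equals $1/((m_1-1)(m_1+m_2+m_3-2))$.
\end{example}

\begin{rmk}
The last step of the proof is a weighted form of the hook length formula for forests \cite[\S5.1.4]{Knuth}. The choice of $\rho_S$ is suggested by the Laurent expansions of the reciprocal of a polynomial at the vertices of its Newton polytope, as in \cite{FPT}.
\end{rmk}

\section{The Strong Monodromy Conjecture for hyperplane arrangements}\label{sec:SMC}

In this section, we apply Theorems \ref{thm:polynomial} and \ref{thm:product} to the two sides of \eqref{eq:functional}, and then pass to zeta functions.

\subsection{The $n/d$ Conjecture}

We prove Theorem \ref{thm:nd} assuming only that \eqref{eq:functional} holds in a neighbourhood of the origin.

\begin{proof}[Proof of Theorem \ref{thm:nd}]
Let $\ell_1,\dots,\ell_r$ be equations of the distinct hyperplanes. Since the arrangement is essential, we may choose coordinates with $\ell_j=x_j$ for $j\le n$. Rescaling the $f_j$, we may assume that each is a monomial in the $\ell_i$. Since they are homogeneous, \eqref{eq:functional} remains true when the coefficient of each $\partial_x^{\bs\gamma}$ in $P$ is replaced by its Taylor component of degree $|\bs\gamma|-d$. So we may assume that $P$ has polynomial coefficients.

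As $0\le c-n\le d-n$, there is a monomial $g$ in the $\ell_i$ of degree $c-n$ that divides $f/(x_1\cdots x_n)$. Moving derivatives to the left, write
\[ g\,P(\bs s)=\sum_{\bs\gamma}\partial_x^{\bs\gamma}\circ w_{\bs\gamma}(x,\bs s), \]
a finite sum with polynomials $w_{\bs\gamma}$. For $\bs N\in\Z^k$, define $\bs m,\bs e\in\Z^r$ by
\[ \ell^{\bs m}=f_1^{N_1}\cdots f_k^{N_k}/g,\qquad \ell^{\bs e}=f_1^{N_1}\cdots f_k^{N_k}/f. \]
These are affine-linear functions of $\bs N$, and $\bs m,\bs e\gg0$ when $\bs N\gg0$. Multiplying \eqref{eq:functional} by $g$ and setting $\bs s=-\bs N$, we obtain the identity
\begin{equation}\label{eq:specialised}
b(-\bs N)\,\ell^{-\bs m}=\sum_{\bs\gamma}\partial_x^{\bs\gamma}\bigl(w_{\bs\gamma}(x,-\bs N)\,\ell^{-\bs e}\bigr)
\end{equation}
in $\cR$. Take $\omega$ and $T_j$ from Theorem \ref{thm:product}, let $\bs N\gg0$, and pair \eqref{eq:specialised} with the polynomial
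\[ \frac{\omega\,\ell^{\bs m}}{x_1\cdots x_n}=u\,\ell^{\bs e},\qquad\text{where } u=\omega\cdot\frac f{g\,x_1\cdots x_n}. \]
By Theorem \ref{thm:product} and Proposition \ref{prop:pairing}\eqref{itm:parts}, the result is
\[ \frac{b(-\bs N)}{a(T_1)\cdots a(T_n)}=\sum_{\bs\gamma}(-\xi)^{\bs\gamma}\bigl\langle u\,\ell^{\bs e},\,w_{\bs\gamma}(x,-\bs N)\,\ell^{-\bs e}\bigr\rangle. \]
Our choice of $g$ makes $u$ logarithmic. By Theorem \ref{thm:polynomial}, applied to each coefficient of $w_{\bs\gamma}$ as a polynomial in $\bs s$, the right side is a polynomial in $\bs N\gg0$ with coefficients in $\cR^\vee$. Apply a linear map $\cR^\vee\to\C$ sending $1$ to $1$. We obtain $Q\in\C[\bs N]$ with
\[ b(-\bs N)=a(T_1)\cdots a(T_n)\,Q(\bs N) \]
for $\bs N\gg0$, and hence identically. Since
\[ a(T_n)=\deg\ell^{\bs m}-n=d_1N_1+\dots+d_kN_k-c, \]
it follows that $d_1s_1+\dots+d_ks_k+c$ divides $b(\bs s)$.
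\end{proof}

\subsection{Zeta functions}

The remaining step is the reduction of \cite[\S2]{BMT} and \cite{Budur}, which we recall for completeness. Let $f=f_1\cdots f_k$ define any hyperplane arrangement. For a log resolution $Y\to\C^n$ of $f$, let $E_i$, $i\in I$, be the components of the inverse image of $\{f=0\}$. For $H\subset I$, let $E_H^\circ$ be the set of points lying on exactly the $E_i$ with $i\in H$. The global topological zeta function of $F$ is
\begin{equation}\label{eq:zeta}
\sum_{H\subset I}\chi(E_H^\circ)\prod_{i\in H}\frac1{\sum_j\ord_{E_i}(f_j)\,s_j+\ord_{E_i}(K_{Y/\C^n})+1}.
\end{equation}
The local one is obtained by intersecting each $E_H^\circ$ with the fibre over a given point.

An \emph{edge} is a nonempty intersection $W$ of hyperplanes of the arrangement. Let $f_{j,W}$ be the product of the linear factors of $f_j$ vanishing on $W$, with their multiplicities. Taking an origin on $W$, the product $\prod_jf_{j,W}$ defines a central essential arrangement in $\C^n/W$. The edge is \emph{dense} if this arrangement is indecomposable. Put
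\[ \Lambda_W(\bs s)=\sum_j\deg(f_{j,W})\,s_j+\codim W. \]
We use the following result \cite[Theorem 3.1]{STV} (see also \cite[Proposition 2.1]{BMT}): blowing up in turn the proper transforms of the unions of the dense edges of dimension $0,1,\dots,n-2$ gives a log resolution of $f$. The statement is local on $\C^n$, so it does not require $f$ to be central. The components $E_W$ are indexed by the dense edges, and the denominator attached to $E_W$ in \eqref{eq:zeta} is $\Lambda_W$.

\begin{proof}[Proof of Theorems \ref{thm:SMC} and \ref{thm:multi}]
Let $b\in B_F$ and let $W$ be a dense edge. Choose affine coordinates $(x,x')$ centred at a general point of $W$, with $W=\{x=0\}$. Near this point, $f_j=u_jf_{j,W}(x)$ with $u_j$ a unit. Conjugation by $\prod_ju_j^{s_j}$ preserves the differential operators that are polynomial in $\bs s$, so $b$ satisfies a local equation \eqref{eq:functional} for the tuple $(f_{j,W})$. Discard the terms involving $\partial_{x'}$, which act by zero, and set $x'=0$. The local form of Theorem \ref{thm:nd} just proved, with $c=\codim W$, shows that $\Lambda_W$ divides $b$. In view of \eqref{eq:zeta}, this proves Theorem \ref{thm:multi} and Theorem \ref{thm:SMC}(1).

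For Theorem \ref{thm:SMC}(2), take $k=1$. We must check that the real part of each pole of $Z_{f,p}$ is a zero of some $\Lambda_W$. This is Igusa's computation \cite[Theorem 8.2.1]{Igusa}; we spell it out because the individual hyperplanes need not be defined over $\Q_p$. The resolution above is defined over $\Q$, and Galois conjugate components have the same $\Lambda_W$. At a point of $Y(\Q_p)$, choose one component $E_W$ from each Galois orbit of components through the point, and a local equation $z_W$ over its field of definition $K_W/\Q_p$. The conjugates of the $z_W$ have independent differentials, so the $K_W$-valued functions $z_W$ form part of an analytic chart. In a small such chart, the integrand, including the Jacobian, is
\[ C_1C_2^s\prod_W\bigl|\mathrm{N}_{K_W/\Q_p}(z_W)\bigr|_p^{\Lambda_W(s)-1} \]
with positive constants $C_1,C_2$. The inverse image of $\Z_p^n$ is compact and open, so it is a finite disjoint union of products of balls in such charts. The integral over each product is an entire function times a product of geometric series, whose poles satisfy $\Lambda_W(\Re s)=0$ for some $W$. This completes the proof.
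\end{proof}

\end{document}
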